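\documentclass[reqno,12pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\Hi}{\mathbf{F}}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\hOm}{\widehat{\Omega}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Aut}{Aut}

\title[Rational curves on quartic del Pezzo surfaces]{Rational curves on quartic del Pezzo surfaces over arbitrary finite fields}
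\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth del Pezzo surface of degree $4$ and Picard rank $\rho$ over $\FF_q$. We show that outside its lines $X$ has $O(e^{\rho-1}q^{e+2})$ points over $\FF_q(t)$ of height at most $q^e$, which is the order predicted by Manin's conjecture. If $X$ is rational over $\FF_q$, we prove the conjectured asymptotic formula with Peyre's constant. Both results hold for every $q$ and in every characteristic.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth del Pezzo surface over a finite field $\FF_q$. A point $x\in X(\FF_q(t))$ is the same thing as a morphism $f\colon\PP^1\to X$ over $\FF_q$, and its anti-canonical height is $H(x)=q^{-K_X\cdot\beta}$, where $\beta=f_*[\PP^1]\in\Pic X$. For an open subset $U\subset X$ we put
\[
N_U(q^e)=\#\{x\in U(\FF_q(t))\colon H(x)\le q^e\}.
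\]
If $\rho$ is the rank of $\Pic X$, then Manin's conjecture \cite{BM} leads one to expect the order of magnitude $e^{\rho-1}q^e$ once accumulating subsets are removed. For surfaces of degree $d\le5$, Glas \cite[Theorem 1.1]{Glas} proved that
\begin{equation}\label{Eq: Glas}
N_U(q^e)=O(C_d^eq^e)
\end{equation}
for a suitable $U$, with $C_4=16$. We shall remove the exponential loss when $d=4$.

From now on $X$ has degree $4$ and $U$ is the complement of its $16$ lines. For $\beta\in\Pic X$, let $N(\beta)$ be the number of points of $U(\FF_q(t))$ of class $\beta$. It vanishes unless $\beta$ is nef.

\begin{theorem}\label{Th: Upper}
Let $X$ be a smooth del Pezzo surface of degree $4$ over any finite field $\FF_q$. Then $N(\beta)=O(q^{-K_X\cdot\beta+2})$ for every $\beta$, and
\[
N_U(q^e)=O(e^{\rho-1}q^{e+2})
\]
for $e\ge1$. The implied constants are absolute.
\end{theorem}

To describe the conjectured main term, let $\phi$ be the Frobenius acting on $\Pic X_{\overline{\FF}_q}$. For a closed point $c\in\PP^1$ write $q_c=q^{\deg c}$, and let $P(T)=\det(1-T\phi)$ and $P_c(T)=\det(1-T\phi^{\deg c})$. Define
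\[
\tau=\frac{q^2}{P(q^{-1})}\prod_{c}P_c(q_c^{-1})\frac{\#X(\FF_{q_c})}{q_c^2}
\qquad\text{and}\qquad
A(e)=\tau\sum_{\substack{\beta\in\Pic X\text{ nef}\\-K_X\cdot\beta\le e}}q^{-K_X\cdot\beta}.
\]
The positive constant $\tau$ is Peyre's Tamagawa number \cite{Peyre}, normalised for counting one class at a time. For split $X$ it is the constant in \cite{DLTT}. For fixed $q$ we have $A(e)\asymp e^{\rho-1}q^e$.

\begin{theorem}\label{Th: Manin}
Let $X$ be a smooth del Pezzo surface of degree $4$ over any finite field $\FF_q$. If $X$ is not minimal, then $N_U(q^e)\sim A(e)$ as $e\to\infty$.
\end{theorem}

By work of Iskovskikh \cite{Isk}, the hypothesis holds precisely when $X$ is rational over $\FF_q$. It covers all split surfaces, and also surfaces without a conic bundle, such as the blow-up of $\PP^2$ in a point of degree $5$. For minimal surfaces we do not obtain an asymptotic formula. However, our upper bound has nearly the conjectured constant, and the exponent $\rho-1$ in Theorem~\ref{Th: Upper} cannot be lowered for any $X$.

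\begin{theorem}\label{Th: Minimal}
For every smooth del Pezzo surface of degree $4$ over $\FF_q$ we have
\[
\limsup_{e\to\infty}\frac{N_U(q^e)}{A(e)}\le1+O(q^{-2}),
\]
with an absolute implied constant. Moreover, for all sufficiently large $e$,
\[
\sum_{\substack{x\in U(\FF_q(t))\\H(x)\le q^e}}\frac1{H(x)}\gg_q\frac{e^\rho}{(\log e)^2}.
\]
\end{theorem}

Let us compare these results with earlier work. Glas and Hochfilzer \cite{GH} showed that $N_U(q^e)\ll_\varepsilon q^{e(5/4+\varepsilon)}$ in characteristic at least $5$, and obtained stronger bounds in odd characteristic when $X$ has a conic bundle. Tanimoto \cite{TanLinear} extended \eqref{Eq: Glas} to non-constant cubic and quartic del Pezzo surfaces in large characteristic, still with an exponential loss. The work closest to ours is that of Das, Lehmann, Tanimoto and Tosteson \cite{DLTT} on split quartic del Pezzo surfaces. For these they prove an upper bound of the correct order. Using a homological sieve, they also obtain an asymptotic formula for the classes in a subcone of the nef cone depending on a parameter $\varepsilon$, provided that $q^\varepsilon>2^{32}$. Tanimoto \cite{TanQuartic} proved a result of the same shape for certain non-constant surfaces of Picard rank $2$. Over $\QQ$, de la Bret\`eche and Browning \cite{BB} established Manin's conjecture for one quartic del Pezzo surface, and Browning and Sofos \cite{BS} found the order of magnitude in the presence of a conic bundle.

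Our proofs view $X$ as a moduli space. A point $x\in X$ determines a conic bundle over the pencil $\Sigma$ of quadrics containing $X$, and this identifies $X$ with the stable locus in a stack of conic bundles. A rational curve on $X$ thus becomes a conic bundle over $\PP^1\times\Sigma$. If stability is ignored, these can be counted by elementary transformations along one of the two rulings, which gives Theorem~\ref{Th: Upper}. For Theorem~\ref{Th: Manin} we then sieve out the unstable fibres. The sieve needs an equidistribution statement, and it is this that we lack for minimal surfaces. The method gives nothing for $d\le3$.

Two of the ingredients are adaptations of known ideas. Over $\mathbb{C}$, our moduli interpretation amounts to the description of $X$ as a moduli space of parabolic bundles with five marked points; see Casagrande \cite{Cas}, and Hassett and Hernandez \cite{HH} for the dictionary with conic bundles. The reduction by elementary transformations is due to Langton \cite{Langton}. Its use for counting bundles on ruled surfaces, including the product formula in Lemma~\ref{Le: Reduction}, goes back to Yoshioka \cite{Yoshioka}; see also Mozgovoy \cite{Moz}. We give proofs, since we need twisted versions in all characteristics.

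\section{Quartic del Pezzo surfaces as moduli spaces}\label{Se: Moduli}
We write $k=\FF_q$, and $k_p$ and $q_p$ for the residue field of a closed point $p$ and its cardinality. The \emph{mass} $|\mathcal G|$ of a groupoid is the sum of $1/\#\Aut(y)$ over its isomorphism classes. We write $\Hi_j$ for the ruled surface $\PP(\OO\oplus\OO(j))$ over $\PP^1$. The source of our rational curves is denoted by $C=\PP^1$.

Embed $X$ anti-canonically in $\PP(V)=\PP^4$ and let $\Sigma\cong\PP^1$ be the pencil of quadrics containing it. The discriminant of the pencil, which in characteristic $2$ means the half-discriminant, has five distinct zeros (see \cite{Reid} and \cite{DD}). Let $R\subset\Sigma$ be the scheme they form. The quadric at a geometric point of $R$ is a cone over $\PP^1\times\PP^1$ whose vertex is not on $X$. Its two rulings give conic classes $F,F'$ on $X$ with $F+F'=-K_X$. The rulings form an \'etale double cover $\tR\to R$, whose involution we denote by $\mu\mapsto\mu'$. Let $R^+$ be the set of closed points of $R$ over which $\tR$ splits, let $R^-$ be its complement, and put
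\[
r=\deg R^-.
\]

\begin{definition}
Let $R'$ be a set of closed points of $R$ and $T$ a $k$-scheme. An object of $\BB_{R'}(T)$ is a flat family of conics $\CC\to T\times\Sigma$ that is smooth away from $T\times R'$ and is \'etale locally given by $uv=\varpi w^2$ along $T\times R'$, where $\varpi$ is a local equation of $R'$. It is equipped with a \emph{marking}, that is, an identification of the scheme of components of its singular conics with $T\times\tR|_{R'}$. Isomorphisms lie over $T\times\Sigma$ and respect markings.

A geometric point of $\BB_{R'}$ is a smooth surface fibred over $\Sigma$. We call it \emph{special} if it has a section of self-intersection at most $-2$, and \emph{unstable} if it has one of self-intersection at most $-3$. It is \emph{stable} if it is not unstable.
\end{definition}

A splitting of $\tR$ over a subset $R''\subset R'$ selects a component of each singular conic above $R''$, and we can contract these components. This identifies $\BB_{R'}(T)$ with the groupoid of objects of $\BB_{R'\setminus R''}(T)$ together with a section over $T\times R''$, the inverse being given by blowing up. Over $\bar k$, the stack $\BB_{R'}$ therefore parameterises surfaces $\Hi_j\to\Sigma$ with a point in each fibre above $R'$. It has two connected components, distinguished by the parity of $j$. Replacing one contracted component $\mu$ by $\mu'$ changes this parity.

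For $\CC\in\BB_{R'}(C)$ we put $S=C\times\Sigma$ and $\deg\CC=K_{\CC/S}^3/2$. For a $\PP^1$-bundle $\PP(\EE)$ this equals $4c_2(\EE)-c_1(\EE)^2$. Let $\mu\in\tR(\bar k)$ lie above $\lambda\in R'(\bar k)$, and let $\CC/\mu$ be obtained by contracting $\mu$. The image of $\mu$ is a section $\ell$ of the ruled surface above $C\times\{\lambda\}$, and we write $m_\mu=m_\mu(\CC)$ for its self-intersection there. The normal bundle of $\ell$ in $\CC/\mu$ is an extension of $\OO$ by $\OO(m_\mu)$, and the relative canonical bundle has degree $-m_\mu$ on $\ell$. The usual formulae for a blow-up now give
\begin{equation}\label{Eq: Contract}
m_{\mu'}=-m_\mu\qquad\text{and}\qquad\deg\CC=\deg(\CC/\mu)+m_\mu.
\end{equation}
All the $m_\mu$ have the same parity. Since they are Galois invariant, $m_\mu=0$ above $R^-$.

\begin{lemma}\label{Le: TwoSections}
Let $\sigma\neq\sigma'$ be sections of a geometric point of $\BB_{R'}$ that meet different components in exactly $w$ fibres. Then $\sigma^2+\sigma'^2+w=2\sigma\cdot\sigma'\ge0$. In particular, there is at most one section of self-intersection at most $-3$, and if $\deg R'\le3$ there is at most one of self-intersection at most $-2$.
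\end{lemma}
\begin{proof}
The class $\sigma-\sigma'$ is a multiple of the fibre plus one component from each of the $w$ fibres. Hence $(\sigma-\sigma')^2=-w$.
\end{proof}

Regard $x\in X(T)$ as a line subbundle of $V\otimes\OO_T$. On $T\times\Sigma$ we have the universal quadratic form of the pencil, with values in $\OO_\Sigma(1)$. Every quadric of the pencil is smooth along $X$, so $\NN_x=x^\perp/x$ is a quadratic bundle of rank $3$, and locally $V$ is the orthogonal sum of $\NN_x$ and a hyperbolic plane. The discriminant of $\NN_x$ is thus a local equation for $R$. It follows that the family of conics $\CC_x\subset\PP(\NN_x)$ is an object of $\BB_R(T)$, marked by the two planes through $x$ in each cone. Let $\BB$ be the geometric component of $\BB_R$ containing the image of $X$. It is defined over $k$.

\begin{proposition}\label{Prop: Moduli}
The map $x\mapsto\CC_x$ is an open immersion $X\to\BB$. It identifies $X$ with the stable locus and $U$ with the non-special locus. If $f\colon C\to X$ has class $\beta$, then
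\[
\deg\CC_f=-K_X\cdot\beta\qquad\text{and}\qquad m_\mu(\CC_f)=M_\mu\cdot\beta,
\]
where $M_\mu=-M_{\mu'}=\pm(F-F')$. Finally, choose $\mu_1,\dots,\mu_5$ above the five geometric points of $R$, and let $\Hi_j$ be the result of contracting them at a point of $\BB$.
\begin{enumerate}[(i)]
\item If $j$ is odd, there are a class $L$ and lines $E_1,\dots,E_5$ such that $M_{\mu_i}=L+2E_i$ and $-K_X-\sum_iM_{\mu_i}=-2L$.
\item If $j$ is even, there is a line $E$ such that $-K_X-\sum_iM_{\mu_i}=4E$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may work over $\bar k$. For a point $x$, let $\xi$ and $h$ be the tautological class and the fibre class on $\PP(\NN_x)$. As $\deg\NN_x=-1$ and $\CC_x\sim2\xi+h$, we have $K_{\CC_x/\Sigma}=-\xi+2h$. A section of $\CC_x$ is an isotropic subbundle $\OO(-a)\subset\NN_x$, and it has self-intersection $a-2$. Since $\NN_x\subset(V/x)\otimes\OO_\Sigma$, we have $a\ge0$, and the sections with $a=0$ correspond to the lines of $X$ through $x$. So $\CC_x$ is stable, and it is special if and only if $x\notin U$.

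The number $m_\mu$ is the degree of a line bundle $M_\mu$ on $\BB$, namely the tangent line to the component $\mu'$ at the node. For $\CC_x$ the node is the vertex of the cone. The quotient of $\NN_x$ by the vertex is $\OO(F-F')\oplus\OO(F'-F)$ as $x$ varies over $X$, and the summands are the two branches. Hence $M_\mu$ pulls back to $\pm(F-F')$, which has square $-4$.

Now suppose that $j$ is odd and let $Y\subset\BB$ be the stable locus. Stability means that $j=1$, that at most one of the five points lies on the negative section, and that no four lie on a section of self-intersection $1$. These conditions are open. The complement of the negative section is the total space of $\OO(1)$. So the five points have coordinates $y_i\in\mathbb{A}^1\cup\{\infty\}$, taken modulo $\Aut(\Hi_1/\Sigma)=H^0(\OO(1))\rtimes\Gm$. The part of $Y$ where all $y_i$ are finite is the plane $\PP(\bar k^5/H^0(\OO(1)))$ minus the images $p_1,\dots,p_5$ of the coordinate vectors. On the part where $y_2,\dots,y_5$ are finite we may normalise $y_4=y_5=0$. This part is then the complement of $p_2,\dots,p_5$ in
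\[
\bigl(\PP^1\times(\mathbb{A}^2\setminus\{0\})\bigr)/\Gm=\operatorname{Bl}_{p_1}\PP^2.
\]
Therefore $Y$ is the blow-up of $\PP^2$ in $p_1,\dots,p_5$, with exceptional curves $E_i=\{y_i=\infty\}$.

In the universal family over $Y\times\Sigma$, the complement of the negative section is an affine bundle under $L\boxtimes\OO(1)$ for some $L\in\Pic Y$. The relative tangent bundle is $L\boxtimes\OO(1)$ twisted by twice the negative section, so $M_{\mu_i}=L+2E_i$. A general linear form on $\PP^2$ is a rational section of $L$ with simple poles along the $E_i$. Thus $L=H-\sum E_i$, where $H$ is the class of a line in $\PP^2$, and $M_{\mu_i}^2=-4$ on $Y$. It follows that $X\to Y$ has degree $1$. Both surfaces have Picard rank $6$, so it is an isomorphism.

We have $-K_X=3L+2\sum E_i$, which gives (i). Replacing $\mu_1$ by $\mu_1'$ gives (ii), with $E=E_1$. The $\PP^1$-bundle obtained from $\CC_f$ has a section with conormal bundle $f^*L\boxtimes\OO(1)$, so it has degree $-2L\cdot\beta$. Now \eqref{Eq: Contract} and (i) give $\deg\CC_f=-K_X\cdot\beta$.
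\end{proof}

The classes $K_X,M_{\mu_1},\dots,M_{\mu_5}$ form a basis of $\Pic X_{\bar k}\otimes\QQ$, and hence $\rho=1+\#R^+$. If $r\ge4$, then either $\rho=1$, or $\rho=2$ and $X$ has two conic fibrations over $k$. In both cases $X$ is minimal. So the hypothesis of Theorem~\ref{Th: Manin} implies that $r\le3$.

\begin{lemma}\label{Le: Mass}
Let $\kappa=\FF_Q$ be a finite extension of $k$. For a closed point $\lambda$ of $R_\kappa$ put $\epsilon_\lambda=1$ if $\tR_\kappa$ splits over $\lambda$ and $\epsilon_\lambda=-1$ otherwise. Then $\prod_\lambda\epsilon_\lambda=1$ and
\[
|\BB(\kappa)|=\frac{\prod_\lambda(Q^{\deg\lambda}+\epsilon_\lambda)}{(Q-1)(Q^2-1)}=\#X(\kappa)+O(1).
\]
If some $\epsilon_\lambda=-1$, then $|\BB(\kappa)|=\#X(\kappa)$.
\end{lemma}
\begin{proof}
The first claim holds because Frobenius preserves the component $\BB$. By the Lefschetz formula, $\#X(\kappa)=Q^2+(1+t)Q+1$ with $t=\sum_{\deg\lambda=1}\epsilon_\lambda$.

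The group $\Aut(\Hi_j/\Sigma)(\kappa)$ has order $Q^3-Q$ for $j=0$ and $(Q-1)Q^{j+1}$ for $j>0$. So the ruled surfaces of either parity have mass $1/((Q-1)(Q^2-1))$. This proves the lemma when all $\epsilon_\lambda=1$.

Otherwise no $\kappa$-point of $\BB$ has a section over $\kappa$, since a section would split $\tR_\kappa$. By Lemma~\ref{Le: TwoSections} every $\kappa$-point is then stable, and so $|\BB(\kappa)|=\#X(\kappa)$. The polynomial $\prod(T^{\deg\lambda}+\epsilon_\lambda)$ is palindromic of degree $5$ and has a double zero at $1$. It therefore equals $(T-1)(T^2-1)(T^2+bT+1)$, and comparing coefficients of $T^4$ gives $b=1+t$.
\end{proof}

\section{Counting families of conic bundles}\label{Se: Counting}
We begin with two counts on ruled surfaces.

\begin{lemma}\label{Le: Sections}
Let $m\ge0$ and $m\equiv j\bmod2$. The number of sections of $\Hi_j$ over $\FF_Q$ of self-intersection $m$ is
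\[
\begin{cases}
Q^{m+1}(1-Q^{-2})&\text{if }j<m,\\
Q^{m+1}&\text{if }j=m>0,\\
Q+1&\text{if }j=m=0,\\
0&\text{if }j>m.
\end{cases}
\]
Suppose that $n=(m-j)/2>0$ and let $D\subset\PP^1$ be a reduced divisor of degree $d$. Then the proportion of these sections whose restriction to $D$ lies in a given set differs from the density of that set by $O(nQ^{3d-n})$.
\end{lemma}
\begin{proof}
The sections are the coprime pairs $(g_1,g_2)$ of binary forms of degrees $(m-j)/2$ and $(m+j)/2$ up to scalars, and the first part is the standard count of such pairs. For the second, fix a primitive residue vector modulo $D$. Apply M\"obius inversion to the pairs with $g_1\neq0$ in this class. A common divisor of degree $i\le n-d$, coprime to $D$, divides $Q^{m+2-2d-2i}+O(Q^{m-n+1-i})$ of them. One of degree $n-d<i\le n$ divides at most $Q^{m+2-2i}$. So the number of coprime pairs is independent of the class up to an error $O(nQ^{m+2-n+d})$. There are at most $Q^{2d}$ classes.
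\end{proof}

A $\PP^1$-bundle with a section of normal bundle $N$ is given by an extension of $\OO$ by $N^{-1}$. On a projective variety over $\FF_Q$, such pairs therefore have mass
\begin{equation}\label{Eq: Ext}
Q^{h^1(N^{-1})-h^0(N^{-1})}/(Q-1).
\end{equation}
On $S$, if $N$ has bidegree $(a,b)$ with $\min(a,b)<0$, this is $q^{-(1-a)(1-b)}/(q-1)$, and the bundles have degree $-2ab$.

Let $\CC\in\BB_{R'}(C)$ and let $\lambda\notin R'$ be a closed point of $\Sigma$. The surface above $C\times\{\lambda\}$ is some $\Hi_{j_\lambda}$ over $k_\lambda$. Let $j_0$ be the corresponding invariant at the geometric generic point of $\Sigma$. Then $j_\lambda\ge j_0$ and $j_\lambda\equiv j_0\bmod2$, with equality for almost all $\lambda$. Given a section $\sigma$ of $\Hi_{j_\lambda}$, we may blow it up and contract the strict transform of $\Hi_{j_\lambda}$. This \emph{elementary transformation} is an involution $(\CC,\sigma)\mapsto(\CC',\sigma')$, and by \eqref{Eq: Contract} it satisfies
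\begin{equation}\label{Eq: Elm}
\sigma'^2=-\sigma^2\qquad\text{and}\qquad\deg\CC'=\deg\CC+2\sigma^2\deg\lambda.
\end{equation}
If $j_\lambda=j>j_0$, we call the transformation along the negative section a \emph{reduction step of index $j$}.

\begin{lemma}\label{Le: Reduction}
After finitely many reduction steps at $\lambda$ we have $j_\lambda=j_0$. Conversely, start from an object with $j_\lambda=j_0$, and give a step of index $j$ the weight $w_j$. Then the total weight of all sequences of inverse steps at $\lambda$ is
\[
\prod_{\substack{j>j_0\\j\equiv j_0\bmod2}}\frac{1-q_\lambda^{j-1}w_j}{1-q_\lambda^{j+1}w_j}.
\]
\end{lemma}
\begin{proof}
Over the strict henselisation at $\lambda$, with uniformiser $\varpi$, write $\CC=\PP(\EE)$. A line subbundle of maximal degree in the generic fibre extends to a map $\OO(a)\to\EE$ with finite zero scheme. If $j_\lambda>j_0$, the special fibre of $\EE$ is $\OO(a')\oplus\OO(b')$ with $b'<a<a'$. So modulo $\varpi$ the map factors through $\OO(a')$, and locally it has the form $(g_1,\varpi g_2)$. The reduction step replaces this by $(g_1,g_2)$, which lowers the length of the zero scheme by $a'-a$. Hence the process terminates.

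An inverse step of index $j$ is the choice of a section of self-intersection $j$. By Lemma~\ref{Le: Sections}, the indices of successive inverse steps are non-decreasing. The first step of index $j$ allows $q_\lambda^{j+1}(1-q_\lambda^{-2})$ choices and each further one $q_\lambda^{j+1}$. Summing the geometric series gives the product.
\end{proof}

Reduction is canonical and steps at different points commute. So the mass of any collection of objects is obtained by multiplying the masses of reduced objects by numbers of inverse sequences.

Choose a splitting of $\tR$ over $R^+$, and let $\BB^-\subset\BB_{R^-}$ be the image of $\BB$ under the contraction. Then
\begin{equation}\label{Eq: MassMinus}
|\BB(k)|=|\BB^-(k)|\prod_{\lambda\in R^+}(q_\lambda+1),
\end{equation}
so that $|\BB^-(k)|\ll q^{r-3}$. There are three cases:
\begin{enumerate}[(A)]
\item $r>0$;
\item $r=0$ and $\BB^-$ consists of the $\Hi_j\to\Sigma$ with $j$ even;
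\item $r=0$ and $\BB^-$ consists of the $\Hi_j\to\Sigma$ with $j$ odd.
\end{enumerate}
For $\Delta\in\ZZ$ and $\nu\in\ZZ/2\ZZ$, let $\Omega^-(\Delta,\nu)$ be the groupoid of objects of $\BB^-(C)$ of degree $\Delta$ with $j_0\equiv\nu$. In cases (B) and (C) we also require the fibre over the geometric generic point of $C$ to be $\Hi_0$ or $\Hi_1$. We call $(\Delta,\nu)$ \emph{admissible} if $4\mid\Delta$ and $\nu=0$ in case (A), if $4\mid\Delta$ in case (B), and if $\Delta\equiv2\nu\bmod4$ in case (C).

\begin{proposition}\label{Prop: Count}
Let $\gamma^-=|\BB^-(k)|(1-q^{-1})^{-1}\prod_{\lambda\in R^-}(1-q_\lambda^{-1})$.
\begin{enumerate}[(i)]
\item We have $|\Omega^-(\Delta,\nu)|\ll q^{\Delta+r-3}$, with an absolute constant, and $\Omega^-(\Delta,\nu)$ is empty unless $(\Delta,\nu)$ is admissible.
\item For admissible pairs, $|\Omega^-(\Delta,\nu)|\sim\gamma^-q^\Delta$ as $\Delta\to\infty$. In case \textup{(C)} there is equality for every admissible pair.
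\item For $\lambda\in R^+$ and $n\ge0$, the objects of $\Omega^-(\Delta,\nu)$ with $j_\lambda>\max(0,-\Delta/2)+n$ have mass $O_q(q^{\Delta-n/4})$.
\end{enumerate}
\end{proposition}
\begin{proof}
We first count all objects of $\BB^-(C)$ with $j_0=0$, in any of the three cases. A reduced object has $j_\lambda=0$ for all $\lambda\notin R^-$. Over $\bar k$, contract one component above each point of $R^-$. Since $m_\mu=0$, we obtain a copy of $\Hi_0$ with a constant section. So the resulting $\PP^1$-bundle is trivial on every $C\times\{\lambda\}$, and the family is geometrically constant. There is a unique trivialisation that is the identity over $0\in C(k)$, so the family is constant over $k$.

A step at $\lambda$ exchanges the two components of $\BB_{R^-}$ exactly when $\deg\lambda$ is odd. Both components have mass $|\BB^-(k)|$. Indeed, reversing the marking at a point of $R$ of odd degree exchanges the components of $\BB_R$, and \eqref{Eq: MassMinus} applies to each. We now use Lemma~\ref{Le: Reduction} with $w_j=z^{2j\deg\lambda}$ and put $u=(qz)^4$. The generating series by degree of the objects with $j_0=0$ is
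\begin{equation}\label{Eq: Product}
|\BB^-(k)|\prod_{\lambda\notin R^-}\prod_{i\ge1}\frac{1-(q^{-1-2i}u^i)^{\deg\lambda}}{1-(q^{1-2i}u^i)^{\deg\lambda}}.
\end{equation}
Let $\zeta(T)=(1-T)^{-1}(1-qT)^{-1}$. Taken over all $\lambda$, the product is
\[
\prod_{i\ge1}\frac{\zeta(q^{1-2i}u^i)}{\zeta(q^{-1-2i}u^i)}=\frac{G(u)}{1-u}.
\]
The absolute values of the coefficients of $G$ have sum $O(1)$, and $G(1)=(1-q^{-1})^{-1}$ by telescoping. The reciprocal of the factor at $\lambda$ has the same boundedness property and equals $1-q_\lambda^{-1}$ at $u=1$. So the coefficients of \eqref{Eq: Product} as a series in $u$ are $O(q^{r-3})$ and tend to $\gamma^-$.

\emph{Case \textup{(A)}.} If $j_0>0$, the negative section over the generic point of $\Sigma$ is unique and rigid, hence defined over $k(\Sigma)$. It gives a rational section of $\CC\to S$, and so a section of the fibre over $k(C)$. This would split $\tR$ over $R^-$. Thus $j_0=0$ for all objects, and (i) and (ii) follow.

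\emph{Case \textup{(B)}.} Our objects are $\PP^1$-bundles on $S$, so we may exchange the roles of $C$ and $\Sigma$. The count above then gives (i) and (ii), with $\nu$ playing the role of the component.

\emph{Case \textup{(C)}.} We again exchange the roles of $C$ and $\Sigma$. A reduced object has all fibres over $C$ equal to $\Hi_1$. It therefore has a canonical section whose normal bundle has degree $-1$ on $\Sigma$ and some degree $a$ on $C$. By \eqref{Eq: Ext}, these objects have degree $2a$ and mass $q^{2a-2}/(q-1)$, and they have $\nu\equiv a$. A step at $c\in C$ changes $\nu$ by $\deg c$ and has odd index, so it preserves admissibility. Lemma~\ref{Le: Reduction} with $w_j=q_c^{-2j}$ gives
\[
|\Omega^-(\Delta,\nu)|=\frac{q^{\Delta-2}}{q-1}\prod_{c}\prod_{j=3,5,\dots}\frac{1-q_c^{-1-j}}{1-q_c^{1-j}}=\frac{q^{\Delta-2}\zeta(q^{-2})}{q-1}=\gamma^-q^\Delta.
\]

It remains to prove (iii), for which we return to reduction at points of $\Sigma$. By one reduction step and the bound for \eqref{Eq: Product}, the objects with $j_0=0$ and $j_\lambda=j>0$ have mass $O_q(q_\lambda^{j+1}q^{\Delta}q_\lambda^{-2j})$. This is satisfactory.

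Suppose that $j_0>0$, so that $r=0$. The negative section over $k(\Sigma)$ defines a section of the fibre over $k(C)$. As this fibre is $\Hi_0$ or $\Hi_1$, the section has self-intersection $b\ge-1$. Let the steps reducing our object be at $\lambda_1,\lambda_2,\dots$, with indices $j_0+2i_1,j_0+2i_2,\dots$, and put
\[
l=\sum_s\deg\lambda_s,\qquad h=4\sum_si_s\deg\lambda_s,\qquad g=(j_0-1)(b+1).
\]
By the proof of Lemma~\ref{Le: Reduction}, the centre of each step lies in the closure of our section, so the step lowers $b$ by $\deg\lambda_s$. The reduced object thus has a section with normal bundle of bidegree $(-j_0,b-l)$, and \eqref{Eq: Elm} gives $\Delta=2j_0b+h$. By \eqref{Eq: Ext} and Lemma~\ref{Le: Sections}, the objects with given $j_0$, $b$ and multiset $\{(\lambda_s,i_s)\}$ have mass at most
\[
q^{-(1+j_0)(1-b+l)}\cdot q^{(j_0+1)l+h/2}=q^{\Delta-2-g-h/2}.
\]
The multisets are counted according to $h$ by $\prod_{i\ge1}\zeta(T^{4i})$, so there are $O_q(q^{h/4})$ for each $h$. The numbers $\Delta,g,h$ determine $j_0b$ and $j_0-b$, and hence at most two pairs $(j_0,b)$. So given $g$ and $h$ contribute $O_q(q^{\Delta-g-h/4})$. Finally, $j_0\le g+1$ if $b\ge0$, and $j_0=(h-\Delta)/2$ if $b=-1$. Therefore
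\[
j_\lambda\le j_0+h/2\le\max(0,-\Delta/2)+1+g+h,
\]
and summing over $g+h\ge n$ proves (iii).
\end{proof}

We now restore the singular conics above $R^+$. By a \emph{type} we mean a pair $(e,m)$, where $e\in\ZZ$ and $m=(m_\mu)$ is a Galois invariant family of integers of the same parity $\nu$ with $m_{\mu'}=-m_\mu$. Every object of $\BB(C)$ has the type $(\deg\CC,(m_\mu(\CC)))$. Since $M_\mu\equiv K_X\bmod2$, every $\beta\in\Pic X$ has the type $(-K_X\cdot\beta,(M_\mu\cdot\beta))$, which determines $\beta$.

Given a type, choose $\mu$ above each $\lambda\in R^+$ such that $m_\lambda:=m_\mu\ge0$. Use this splitting to define $\BB^-$, and put
\[
\Delta=e-\sum_{\lambda\in R^+}m_\lambda\deg\lambda.
\]
Let $\hOm(e,m)$ be the groupoid of objects of $\BB(C)$ of type $(e,m)$ whose contraction lies in $\Omega^-(\Delta,\nu)$. Such an object is an object of $\Omega^-(\Delta,\nu)$ together with a section $\ell_\lambda$ of $\Hi_{j_\lambda}$ of self-intersection $m_\lambda$ for each $\lambda\in R^+$. Let $\Omega(e,m)$ consist of the objects of type $(e,m)$ whose generic fibre over $C$ is not special. Contraction does not lower self-intersections, so $\Omega(e,m)\subset\hOm(e,m)$.

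\begin{proof}[Proof of Theorem~\ref{Th: Upper}]
Proposition~\ref{Prop: Count}(i) and Lemma~\ref{Le: Sections} give
\begin{equation}\label{Eq: Uniform}
|\hOm(e,m)|\ll q^{\Delta+r-3}\prod_{\lambda\in R^+}q_\lambda^{m_\lambda+1}=q^{e+2}
\end{equation}
for every type. By Proposition~\ref{Prop: Moduli}, $N(\beta)$ is the mass of the objects of $\Omega(\beta)$ all of whose fibres over $C$ are stable. This proves the first bound. A nef class of degree $e$ has $|m_\mu|\le e$, so there are at most $(2e+1)^{\rho-1}$ such classes. The second bound follows.
\end{proof}

Fix $0<\eta<1/4$. We call a class $\beta\in\Pic X$ of degree $e$ \emph{deep} if $E\cdot\beta\ge\eta e$ for every geometric line $E$ and $m_\lambda\ge\eta e$ for every $\lambda\in R^+$. For a closed point $c\in C$ let
\[
\delta_c=\#X(k_c)/|\BB(k_c)|.
\]
This is positive because $\#X(k_c)\equiv1\bmod q_c$, and it is $1+O(q_c^{-2})$ by Lemma~\ref{Le: Mass}.

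\begin{proposition}\label{Prop: Total}
There is a constant $\gamma$ with $\gamma\prod_c\delta_c=\tau$ such that $|\hOm(\beta)|\sim\gamma q^e$ as $e\to\infty$, uniformly for deep classes $\beta$ of degree $e$.
\end{proposition}
\begin{proof}
In case (B), Proposition~\ref{Prop: Moduli}(ii) gives $\Delta=4E\cdot\beta\ge4\eta e$. The same holds in case (A): there $m_\mu=0$ above $R^-$, so that $\nu=0$, and we can choose the components above $R^-$ so that $j$ is even. In case (C) we have $\Delta=-2L\cdot\beta$ and $m_{\mu_i}=L\cdot\beta+2E_i\cdot\beta$. So in every case $(\Delta,\nu)$ is admissible and
\begin{equation}\label{Eq: Deep}
m_\lambda-\max(0,-\Delta/2)\ge\eta e\qquad(\lambda\in R^+).
\end{equation}
By Proposition~\ref{Prop: Count}(iii), all objects of $\hOm(\beta)$ outside a set of mass $O_q(q^{e-\eta e/8})$ satisfy
\begin{equation}\label{Eq: Room}
j_\lambda\le m_\lambda-\eta e/2\qquad(\lambda\in R^+).
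\end{equation}
Write $\Pi(T)=\prod_{\lambda\in R}(1-T^{\deg\lambda})$, and let $\Pi_c$ be the analogous polynomial for $R_{k_c}$. Proposition~\ref{Prop: Count}(ii), Lemma~\ref{Le: Sections} and \eqref{Eq: MassMinus} give the asymptotic formula, with
\[
\gamma=\gamma^-\prod_{\lambda\in R^+}q_\lambda(1-q_\lambda^{-2})=\frac{|\BB(k)|\,\Pi(q^{-1})}{1-q^{-1}}.
\]
Since $P_c(T)=(1-T)\prod_\lambda(1-\epsilon_\lambda T^{\deg\lambda})$, Lemma~\ref{Le: Mass} reads
\[
|\BB(k_c)|=\frac{q_c^2\,\Pi_c(q_c^{-2})}{(1-q_c^{-2})P_c(q_c^{-1})}.
\]
Evaluating the zeta functions of $C\times R$ and $C$, we find that
\[
\prod_c\frac{1-q_c^{-2}}{\Pi_c(q_c^{-2})}=\frac{(1-q^{-1})(1-q^{-2})}{\Pi(q^{-1})\Pi(q^{-2})}.
\]
The last three formulae together give $\gamma\prod_c\delta_c=\tau$.
\end{proof}

\section{Removing unstable fibres}\label{Se: Sieve}
In this section implied constants may depend on $q$ and $\eta$, unless stated otherwise. For $\CC\in\BB_{R'}(C)$ and a closed point $c\in C$, we write $\CC_c\in\BB_{R'}(k_c)$ for the fibre, and we abbreviate $d=\deg c$ and $Q=q_c$. The \emph{pattern} of a section of $\CC_c$ is the set of components that it meets. There are at most $32$ patterns. Contracting the other components and using Lemma~\ref{Le: Sections}, we see that
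\begin{equation}\label{Eq: FewSections}
\#\{\text{$k_c$-sections of $\CC_c$ of self-intersection $s$}\}\ll Q^{\max(s+1,0)}.
\end{equation}

\begin{lemma}\label{Le: Vertical}
Let $r'=\deg R'$. There is an involution $(\CC,\sigma)\mapsto(\CC',\sigma')$ on pairs consisting of $\CC\in\BB_{R'}(C)$ and a $k_c$-section $\sigma$ of $\CC_c$, which does not change $\CC$ away from $c$. The sections $\sigma$ and $\sigma'$ have opposite patterns, and
\[
\sigma^2+\sigma'^2=-r',\qquad\deg\CC'=\deg\CC+(2\sigma^2+r')d.
\]
Each $m_\mu$ changes by at most $d$, by an amount depending only on $c$ and the pattern.
\end{lemma}
\begin{proof}
Suppose first that $d=1$. Contract the components that $\sigma$ misses. This gives a $\PP^1$-bundle on $S$ with $r'$ geometric curves $\ell_i$ disjoint from $\sigma$. Perform the elementary transformation along $\sigma$. By \eqref{Eq: Elm} it adds $2\sigma^2$ to the degree and produces a section of self-intersection $-\sigma^2$. The transform of each $\ell_i$ meets this section, and its self-intersection has increased by $1$. Blowing up these curves gives $(\CC',\sigma')$, and the formulae follow from \eqref{Eq: Contract}. Doing this twice gives back $(\CC,\sigma)$ outside finitely many points of $S$. It then does so everywhere, since a vector bundle with a quadratic form on $S$ is determined by its restriction to the complement of a finite set.

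In general, we make the construction over $k_c$ at a rational point above $c$ and glue the result to $\CC|_{C\setminus\{c\}}$ by \'etale descent. Over $\bar k$ this is a composite of $d$ transformations of the first kind.
\end{proof}

If $\sigma^2=-a$, then this transformation lowers the degree by $(2a-r')d$ and $\sigma'^2=a-r'$. We call it a \emph{step of index $a$ at $c$}. We first apply it to $\BB^-$.

\begin{lemma}\label{Le: Equi}
Suppose that $r\le3$.
\begin{enumerate}[(i)]
\item For every $c$, the objects of $\Omega^-(\Delta,\nu)$ with special fibre at $c$ have mass $O(q^\Delta/Q)$.
\item Let $D$ be a finite set of closed points of $C$, and let $y_c\in\BB^-(k_c)$ for $c\in D$. For admissible $(\Delta,\nu)$, the proportion by mass of objects of $\Omega^-(\Delta,\nu)$ with $\CC_c\cong y_c$ for all $c\in D$ tends to
\[
\prod_{c\in D}\frac1{\#\Aut(y_c)\,|\BB^-(k_c)|}
\]
as $\Delta\to\infty$. In case \textup{(C)} there is equality for every admissible pair.
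\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma~\ref{Le: TwoSections}, a special fibre has a unique section of self-intersection $-a\le-2$, and so admits a canonical step. By \eqref{Eq: FewSections} and Proposition~\ref{Prop: Count}(i), the mass in (i) is therefore
\[
\ll\sum_{a\ge2}Q^{a-r+1}q^\Delta Q^{-(2a-r)}\ll q^\Delta/Q.
\]

For (ii), we first describe $\BB^-(k_c)$. Lemma~\ref{Le: Mass} shows that $r\in\{0,2,3\}$. There is just one non-special geometric point. For $r>0$ it is $\Hi_0$ blown up in $r$ points lying on distinct constant sections. Its automorphism group is smooth and connected of dimension $3-r$. By Lang's theorem it has a unique form $y_0$ over $k_c$, and $\#\Aut(y_0)=Q^{3-r}(1+O(Q^{-1}))$.

Let $\pi$ be a pattern defined over $k_c$. A conic bundle with a section of pattern $\pi$ and self-intersection $s$ is the same as a ruled surface with such a section and a point off it in each fibre above $R^-$. By \eqref{Eq: Ext}, these pairs have mass
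\begin{equation}\label{Eq: Pairs}
Q^{s+r-1}/(Q-1).
\end{equation}
For $s=-a\le-2$ they form a single isomorphism class $y_{a,\pi}$, because $H^1(\OO(a))=0$ and $H^0(\OO(a))$ surjects onto the fibres above $R^-$. The special points of $\BB^-(k_c)$ are those $y_{a,\pi}$ that lie in $\BB^-$.

Repeated steps remove all special fibres. For $r=0$ this is Lemma~\ref{Le: Reduction}, and for $r>0$ it holds because degrees are non-negative by \eqref{Eq: Product}. Let $Z_c(y;z)$ be the sum of $z^{\text{increase in degree}}$ over all sequences of inverse steps at $c$ leading from $y_0$ to $y$, and put $Z_c(z)=\sum_yZ_c(y;z)$. Let $n_{a,\pi}(y)$ be the number of sections of $y$ of self-intersection $a-r$ and pattern opposite to $\pi$. Then
\begin{equation}\label{Eq: Recursion}
Z_c(y_0;z)=1,\qquad Z_c(y_{a,\pi};z)=z^{(2a-r)d}\sum_yn_{a,\pi}(y)Z_c(y;z).
\end{equation}
By Lemma~\ref{Le: TwoSections}, $n_{a,\pi}(y_{a',\pi'})=0$ unless $a'<a$ or $(a',\pi')=(a,\pi)$. In the latter case the sections in question are disjoint from the special one and form a torsor under $H^0(\OO(a-r))$, so there are $Q^{a-r+1}$ of them. At $z=q^{-1}$ the system \eqref{Eq: Recursion} is thus triangular, with diagonal coefficients $Q^{1-a}<1$ on the right, and it has a unique solution. On the other hand, \eqref{Eq: Pairs} gives
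\begin{equation}\label{Eq: Balance}
\sum_y\frac{n_{a,\pi}(y)}{\#\Aut(y)}=\frac{Q^{a-1}}{Q-1}=\frac{Q^{2a-r}}{\#\Aut(y_{a,\pi})}.
\end{equation}
Hence $Z_c(y;q^{-1})=\#\Aut(y_0)/\#\Aut(y)$. So we must show that the proportion in (ii) tends to
\begin{equation}\label{Eq: Ratio}
\prod_{c\in D}Z_c(y_c;q^{-1})/Z_c(q^{-1}).
\end{equation}

In case (C), we saw that the objects of degree $\Delta$ without special fibres have mass $q^{\Delta-2}/(q-1)$ for every even $\Delta$. The proportion is therefore exactly \eqref{Eq: Ratio}.

In cases (A) and (B), an object without special fibres contracts over $\bar k$ to a $\PP^1$-bundle pulled back from $C$. As $m_\mu=0$ above $R^-$, it has degree $0$. In case (B) these objects have the same mass for both values of $\nu$. The generating series of the objects with prescribed fibres is thus a constant, independent of $D$, times
\begin{equation}\label{Eq: Euler}
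\prod_{c\in D}Z_c(y_c;z)\prod_{c\notin D}Z_c(z).
\end{equation}
Let $|z|\le q^{-19/20}$. The inverse steps of index $a$ from a given fibre have total weight $O(Q^{1-9a/10})$, and at most $Q^{1-9a/10}$ if the previous step also had index $a$. Since indices are non-decreasing, the non-empty sequences other than a single step of index $2$ contribute $O(Q^{-8/5})$ to $Z_c(z)$. Moreover, \eqref{Eq: Balance} with $a=2$ gives $n_{2,\pi}(y_0)=\#\Aut(y_0)$. Let $\Theta$ be the finite $k$-scheme of patterns $\pi$ with $y_{2,\pi}\in\BB^-$. Its degree is $1,2,4$ for $r=0,2,3$, that is, $4/(4-r)$. We obtain
\[
Z_c(z)=1+\#\Theta(k_c)Q^{-1}(qz)^{(4-r)d}+O(Q^{-8/5}).
\]
Comparison with the zeta function of $C\times\Theta$ shows that \eqref{Eq: Euler} is the product of
\[
\prod_{\theta\in\Theta}\bigl(1-(qz)^{(4-r)\deg\theta}\bigr)^{-1}
\]
and a function that is holomorphic for $|z|<q^{-19/20}$ and positive at $z=q^{-1}$. By Proposition~\ref{Prop: Count}(i), the series \eqref{Eq: Euler} is a power series in $u=(qz)^4$ with bounded coefficients. So $\Theta$ is a single closed point, and the only singularity in $|u|<q^{1/5}$ is a simple pole at $u=1$. The coefficients therefore converge, and comparing residues with the case $D=\emptyset$ gives \eqref{Eq: Ratio}.
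\end{proof}

Next we apply Lemma~\ref{Le: Vertical} to $\BB$. Let $\CC\in\Omega(e,m)$. At an unstable fibre there is a canonical step of index $a\ge3$, and it lowers the degree by $(2a-5)d$. Objects with stable generic fibre have no non-trivial automorphisms, so \eqref{Eq: Uniform} shows that the degrees which occur are bounded below. After finitely many steps we therefore reach $\CC_f$, for a morphism $f\colon C\to X$ that meets $U$ and has degree $e_0\ge0$. At most $e-e_0$ fibres have been changed. The sum of the lines is $-4K_X$, so at most $4e_0$ of the others are special. We conclude that
\begin{equation}\label{Eq: FewSpecial}
\#\{c\colon\CC_c\text{ is special}\}\le4e\qquad\text{for all }\CC\in\Omega(e,m).
\end{equation}

\begin{proposition}\label{Prop: PerClass}
If $r\le3$, then $N(\beta)\sim\tau q^e$ as $e\to\infty$, uniformly for deep classes $\beta$ of degree $e$.
\end{proposition}
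\begin{proof}
Suppose that an object of $\Omega^-(\Delta,\nu)$ satisfies \eqref{Eq: Room}. By Lemma~\ref{Le: Sections}, the restrictions of the sections $\ell_\lambda$ to any reduced divisor on $C$ of degree at most $\sqrt e$ are then equidistributed, up to an error exponentially small in $e$. A point of $\BB(k_c)$ is a point $y$ of $\BB^-(k_c)$ with a point on each conic above $R^+_{k_c}$, and the number of choices does not depend on $y$. By Lemma~\ref{Le: Equi}(ii), the fibres of the objects of $\hOm(\beta)$ at finitely many fixed points $c$ are therefore asymptotically independent, and distributed on $\BB(k_c)$ according to mass. Together with Proposition~\ref{Prop: Total}, this shows that for fixed $d_0$ the objects whose fibres are stable at all $c$ with $\deg c\le d_0$ have mass
\begin{equation}\label{Eq: Main}
\Bigl(\gamma\prod_{\deg c\le d_0}\delta_c+o(1)\Bigr)q^e.
\end{equation}

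We also need a uniform bound. Let $(e',m')$ be a type whose entries differ from those of $\beta$ by at most $\sqrt e$, and let $d=\deg c\le\sqrt e$. We claim that for large $e$,
\begin{equation}\label{Eq: Special}
|\{\CC\in\hOm(e',m')\colon\CC_c\text{ is special}\}|\ll q^{e'}/Q.
\end{equation}
Indeed, \eqref{Eq: Deep} holds for $(e',m')$ up to $O(\sqrt e)$, so the $\ell_\lambda$ are again equidistributed at $c$ with an exponentially small error. The objects whose contraction is special at $c$ are covered by Lemma~\ref{Le: Equi}(i). For the others, note that the points of $\BB(k_c)$ above $y_0$ have mass $\gg Q^2$, while the special points of $\BB(k_c)$ have mass $|\BB(k_c)|-\#U(k_c)\ll Q$. This proves \eqref{Eq: Special}.

An object of $\hOm(\beta)$ that is not in $\Omega(\beta)$ has only special fibres. Taking $d=\lfloor\sqrt e\rfloor$ in \eqref{Eq: Special}, we see that these objects have mass $o(q^e)$.

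It remains to bound the mass of the objects of $\Omega(\beta)$ with an unstable fibre at some $c$ of degree $d>d_0$. One step turns such an object into a pair $(\CC',\sigma')$ with $\CC'\in\Omega(e-(2a-5)d,m')$ and $\sigma'^2=a-5$, where $m'$ is determined by $c$ and the pattern. For given $c$, by \eqref{Eq: Uniform} and \eqref{Eq: FewSections} the indices $a\ge4$ contribute
\[
\ll\sum_{a\ge4}Q^{a-4}q^eQ^{-(2a-5)}\ll q^eQ^{-3}.
\]
If $a=3$, then $\CC'$ has degree $e-d$, its fibre at $c$ is special, and there are $O(1)$ choices for $\sigma'$. For $d\le\sqrt e$, the contribution of $c$ is $O(q^eQ^{-2})$ by \eqref{Eq: Special}. For $d>\sqrt e$ we treat all $c$ of degree $d$ together. There are $O(d^5)$ possible $m'$, so \eqref{Eq: Uniform} and \eqref{Eq: FewSpecial} give a contribution $O(d^5eq^{e-d})$. Summing over $d>d_0$, we obtain $O(q^{e-d_0})+o(q^e)$ in total.

We now let $e\to\infty$ and then $d_0\to\infty$ in \eqref{Eq: Main}. Since $\gamma\prod_c\delta_c=\tau$, the result follows.
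\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th: Manin}]
We prove the asymptotic formula whenever $r\le3$, which includes all non-minimal surfaces. On the classes of a fixed degree $e$, the function $4E\cdot\beta$ is either equal to $e$ or is a non-constant affine function of the $\rho-1$ free coordinates $m_\mu$. Hence only $O(\eta e^{\rho-1})+o(e^{\rho-1})$ nef classes of degree $e$ fail to be deep. We apply Theorem~\ref{Th: Upper} to these and Proposition~\ref{Prop: PerClass} to the others. This gives $N_U(q^e)=(1+O(\eta)+o(1))A(e)$, where the constant in $O(\eta)$ does not depend on $\eta$. Now let $\eta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Th: Minimal}]
By the previous proof we may assume that $r\ge4$. The same argument, using $N(\beta)\le|\hOm(\beta)|$ and Proposition~\ref{Prop: Total}, bounds the upper limit by $\prod_c\delta_c^{-1}$. By Lemma~\ref{Le: Mass} we have $\delta_c=1$ when $\deg c=1$, so this product is $1+O(q^{-2})$ with an absolute constant.

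For the lower bound, note that every object of $\BB(C)$ now lies in some $\hOm(e,m)$. Its generic fibre is stable, since otherwise the pattern of the unique destabilising section would split $\tR$. As before, it therefore reduces to $\CC_f$ for some $f\colon C\to X$. Give an object of degree $n$ the weight $q^{-n}$. By Proposition~\ref{Prop: Total}, the objects of degree at most $e$ have total weight $\gg e^\rho$. Those reducing to a given $f$ have total weight at most $H(f)^{-1}\prod_{\deg c\le e}W_c(f)$, where $W_c(f)$ counts the sequences of inverse steps at $c$, a step of index $a$ having weight $Q^{5-2a}$. By Lemma~\ref{Le: TwoSections} the indices are non-decreasing, and a repeated index allows at most $Q^{\max(a-4,0)}$ choices. With \eqref{Eq: FewSections} this gives
\[
W_c(f)=1+n_cQ^{-1}+O(Q^{-2}),
\]
where $n_c\le2$ is the number of lines over $k_c$ through $f(c)$.

If $f$ meets $U$ and has degree at most $e$, then $n_c=0$ outside a set of points of total degree at most $4e$. So $\prod_cW_c(f)\ll(\log e)^2$ by Mertens' theorem. Suppose instead that $f$ does not meet $U$. No line $E$ is defined over $k$, since the signs of the odd numbers $M_\mu\cdot E$ would split $\tR$. Thus $f$ is constant, with value the intersection of two conjugate lines. Their sum is a conic class over $k$, so this can only happen when $\rho=2$. There are $O(1)$ such $f$. For each of them $n_c=0$ when $\deg c$ is odd, and hence $\prod_{\deg c\le e}W_c(f)\ll e=o(e^\rho)$. The lower bound follows.
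\end{proof}

\end{document}
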